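\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sA}{\mathcal A}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\hR}{\hat R}
\newcommand{\bB}{\overline B}
\newcommand{\ind}[1]{\mathbf 1_{#1}}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\re}{Re}

\title{Polar sets for controlled martingales:\\
Cartan's theorem without an energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
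\maketitle

\begin{abstract}
We prove that negligible sets are polar for every Bellman operator
$\max_{a\in\sA}\tr(aD^2w)$ which is uniformly elliptic or rotation
invariant. This covers Pucci's maximal operator and the
$p$-plurisubharmonic functions of Harvey and Lawson. It follows that locally
polar sets are polar, that analytic sets are capacitable, and that an
analytic set is polar exactly when no admissible martingale hits it. The
proof replaces energy by dynamic programming over sets of martingale laws.
We also show that $p$-plurisubharmonic functions need not be
quasi-continuous, and that the main theorem fails for some degenerate
operators.
\end{abstract}

\section{Introduction}
This paper identifies the exceptional sets of a large class of fully
nonlinear potential theories. We first isolate a property of a controlled
Markov family which forces its negligible sets to be polar, and then verify
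it for the two main classes of convex operators with constant coefficients.

The infimum of a family of superharmonic functions need not be lower
semicontinuous. The set where it differs from its regularization is called
negligible, and Cartan \cite{Car45} proved that such a set is polar: some
superharmonic function is infinite on it. The Kellogg property and the
capacitability of Borel sets are both tied to this fact. For
plurisubharmonic functions, the corresponding statement and the equivalence
of local and global polarity became known as the two problems of Lelong.
They were solved by Bedford and Taylor \cite{BedTay82} and by Josefson
\cite{Jos78}, respectively. Similar theories now exist for equations of
$p$-Laplace type \cite{HKM93}, for real and complex Hessian equations
\cite{TruWan02,Lab02,SadAbd12}, and for nonlocal variational equations
\cite{BBK26}. Probabilistic descriptions of the complex polar sets, based on
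Dirichlet forms, are given in \cite{FukOka87} and \cite{KLL26}.

Each of these theories has a divergence structure. Less is known without
one. For Pucci's operators and for the cones of Harvey and Lawson there are
results on capacities and removable singularities
\cite{Lab02b,AGV13,HarLaw14} and, in the uniformly elliptic case, a Wiener
criterion \cite{LeeLee22}. To our knowledge, it has remained open whether
negligible sets are polar and Borel sets capacitable, both for Pucci's
operator and for $p$-plurisubharmonic functions. Cartan's theorem itself
only shows that their negligible sets have Newtonian capacity zero, which is
a weaker property.

\subsection{Nondivergence operators and sets of laws}
The operator $\max_{a\in\sA}\tr(aD^2w)$ comes with no energy to minimize. It
does come with a control problem: steer a martingale whose covariance rate
stays in $\sA$ so as to maximize the probability of hitting a given set.

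We treat this problem by the method of \v Zitkovi\'c \cite{Zit14} (see also
\cite{NutHan13,ElKTan13}). The controls are the laws themselves, and the
dynamic programming principle (DPP) follows from three properties of the set
of laws: analyticity, stability under concatenation, and stability under
disintegration. No reference measure is involved, which matters here because
the laws are not dominated. The DPP lets us modify a target inside one ball
and measure the effect on the boundary of that ball alone.

\subsection{An abstract version of Cartan's theorem}
Our only hypothesis, called \define{equicontinuity}, is a scale-invariant
modulus of continuity for maximal hitting probabilities away from the
target. Theorem \ref{thm:main} derives Cartan's theorem, capacitability and
a hitting formula from it.

The main new step is Lemma \ref{lem:cover}. Given a set $A$ and an open set
$V\supseteq A$, it produces a smaller open neighborhood of $A$ whose hitting
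probability is controlled at \emph{every} point outside $V$. When $A$ is a
suitable piece of a negligible set, a martingale which has just reached $V$
goes on to hit the new neighborhood with probability at most $1/2$. So every
neighborhood of $A$ can be improved by a factor of two, and $A$ is polar.

Some of the ingredients have well-known ancestors. The piece $A$ is chosen
by a Baire-category version of the Evans--Vasilesco continuity principle. In
linear theory, Hansen and Netuka \cite{HanNet16} have derived the polarity
of semipolar sets from a triangle property of the Green function, without
symmetry. Capacitability theorems for gambling problems in discrete time are
due to Maitra, Purves and Sudderth \cite{MPS91}.

\subsection{Applications and counterexamples}
Equicontinuity holds when $\sA$ is uniformly elliptic. It also holds when
$\sA$ is rotation invariant, however degenerate it may be. Theorem
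\ref{thm:appl} collects the consequences, and Theorem \ref{thm:kellogg}
gives the Kellogg property.

Two examples delimit the result. The standard route to Cartan's theorem
passes through quasi-continuity, and we show that quasi-continuity is false
for $p$-plurisubharmonic functions when $3\le p<n$. We also exhibit a
degenerate $\sA$ for which both of Lelong's problems have a negative answer.
Our theorem does not contain that of Bedford and Taylor, since the
plurisubharmonic cone is not equicontinuous, and we do not treat nonconvex
operators.

\subsection{Organization}
Section \ref{sec:frame} contains the framework, the abstract theorem,
sufficient conditions for equicontinuity, and the degenerate counterexample.
Section \ref{sec:appl} deals with specific equations. The standard facts we
use are listed in the appendix as (A1)--(A6).

\section{A control-theoretic framework for polar sets}\label{sec:frame}

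\subsection{The ingredients}
Let $n\ge2$, and let $\sA$ be a compact convex set of positive semidefinite
$n\times n$ matrices of trace one, with $I/n\in\sA$. After a linear change
of coordinates, every closed convex cone of positive semidefinite matrices
with a nonsingular member is generated by such a set. We write $B(x,r)$ and
$\bB(x,r)$ for open and closed balls, and $cB$ for the ball concentric with
$B$ and $c$ times as large.

\paragraph{Supersolutions and small sets}
For an open set $U\subseteq\R^n$, let $\sS(U)$ consist of the superharmonic
functions $w:U\to(-\infty,\infty]$ such that
\[
 \tr(aD^2w)\le0\quad\text{in the sense of distributions, for all }a\in\sA.
\]
Superharmonic functions are lower semicontinuous and locally integrable. The
nonnegative members of $\sS(U)$ form $\sS_+(U)$. In the language of
\cite{HarLaw14}, $-w$ is subharmonic for the convex cone subequation dual to
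$\sA$. The largest lower semicontinuous minorant of a function $u$ is
denoted by $\hat u$. A set $E$ is called
\begin{enumerate}
\item \define{polar} if $E\subseteq\{w=\infty\}$ for some $w\in\sS(\R^n)$,
\item \define{locally polar} if each of its points has a neighborhood $U$
with $E\cap U\subseteq\{w=\infty\}$ for some $w\in\sS(U)$,
\item \define{negligible} if $E\subseteq\{u>\hat u\}$, where $u=\inf\sW$ and
$\sW\subseteq\sS(U)$ is a nonempty family, locally uniformly bounded from
below on some open set $U$.
\end{enumerate}
Countable unions of polar sets are polar, by (A2).

\paragraph{The controlled family}
A continuous martingale $Y$, on any filtered probability space, is
\define{admissible} if $d\langle Y\rangle_t=a_t\,dt$ with $a_t\in\sA$. In
that case $|Y_t|^2-t$ is a martingale, so $Y$ leaves every bounded set. Let
$X$ be the coordinate process on $C([0,\infty),\R^n)$, let $(\theta_t)$ be
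the shifts, and let $\sP^x$ be the set of laws under which $X$ is admissible
and $X_0=x$.

The family $(\sP^x)_{x\in\R^n}$ has the following three properties (see
\cite[Section 3]{NutHan13}), where $\tau$ is an almost surely finite
stopping time of the raw filtration.
\begin{enumerate}
\item \emph{Analyticity:} the set $\{(x,\PP):\PP\in\sP^x\}$ is analytic.
\item \emph{Concatenation:} following $\PP\in\sP^x$ until $\tau$ and
$\nu_{X_\tau}$ afterwards gives a law in $\sP^x$, for every universally
measurable kernel $\nu$ with $\nu_y\in\sP^y$.
\item \emph{Disintegration:} under $\PP\in\sP^x$, the conditional law of
$\theta_\tau$ given the past belongs almost surely to $\sP^{X_\tau}$.
\end{enumerate}

\paragraph{The hitting problem}
Let $\Omega$ be an open ball and $\zeta$ the exit time from $\Omega$. For
$E\subseteq\Omega$ open or compact, we set
\[
 \Gamma_E=\{X_t\in E\text{ for some }t\in[0,\zeta)\},\qquad
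 v_E(x)=\sup_{\PP\in\sP^x}\PP[\Gamma_E].
\]
Then $v_E=1$ on $E$ and $v_E=0$ outside $\Omega$. On open sets, the map
$O\mapsto v_O$ is monotone, subadditive and continuous along increasing
sequences. The ball $\Omega$ is suppressed in the notation.

\begin{proposition}[DPP]\label{pro:dpp}
Let $E\subseteq\Omega$ be open or compact. For each $\eps>0$ there is a
universally measurable kernel $\nu$ with $\nu_y\in\sP^y$ and
$\nu_y[\Gamma_E]\ge v_E(y)-\eps$ for all $y$. If $\tau\le\zeta$ is a
stopping time of the raw filtration and
$\Lambda=\{X_t\in E\text{ for some }t<\tau\}$, then
\begin{equation}\label{equ:dpp}
 v_E(x)=\sup_{\PP\in\sP^x}
 \EE^{\PP}\big[\ind{\Lambda}+\ind{\Lambda^c}\,v_E(X_\tau)\big].
\end{equation}
\end{proposition}

\begin{proof}
We argue as in \cite{Zit14}. Since $\Gamma_E$ is Borel, analyticity and the
selection theorem \cite[Propositions 7.47 and 7.50]{BerShr78} show that
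$v_E$ is upper semianalytic and provide $\nu$. We have
\[
 \ind{\Gamma_E}=\ind{\Lambda}+\ind{\Lambda^c}\,
 (\ind{\Gamma_E}\circ\theta_\tau).
\]
Disintegration at $\tau$ gives ``$\le$'' in \eqref{equ:dpp}, and
concatenation with $\nu$ gives ``$\ge$''.
\end{proof}

\begin{lemma}\label{lem:super}
Let $w\in\sS_+(\Omega)$ and let $Y$ be admissible, with $Y_0=x\in\Omega$ and
exit time $\zeta$. For $\lambda>0$ and any stopping time $\sigma$ of the
right-continuous filtration,
\[
 \lambda\,\PP\big[w(Y_t)>\lambda\text{ for some }t\in[\sigma,\zeta)\big]
 \le\EE\big[w(Y_\sigma)\ind{\{\sigma<\zeta\}}\big]\le w(x).
\]
Moreover, for open $O\subseteq\Omega$, the function $v_O$ is the least
member of $\sS_+(\Omega)$ which is at least $1$ on $O$.
\end{lemma}

\begin{proof}
Let $\zeta'$ be the exit time from a smaller concentric ball, and let
$w_k\uparrow w$ be mollifications, as in (A1). By It\^o's formula,
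$w_k(Y_{t\wedge\zeta'})$ is a nonnegative continuous supermartingale, so both
inequalities hold for $w_k$ and $\zeta'$. They pass to $w$ and $\zeta$ by
monotone convergence. In particular, $v_O\le w$ if $w\ge1$ on $O$.

It remains to show that $v_O\in\sS(\Omega)$. The set $\Gamma_O$ is open and
$\sP^x$ is a translate of $\sP^0$, so $v_O$ is lower semicontinuous. By
\eqref{equ:dpp}, $v_O(x)\ge\EE^\PP[v_O(X_\tau)]$ for all $\PP\in\sP^x$.
Brownian motion and exit times from small balls show that $v_O$ is
superharmonic. A constant covariance $a\in\sA$ and $\tau=t\wedge\zeta$ give
\[
 v_O(x)\ge\EE\big[v_O(x+a^{1/2}W_t)\big]-o(t),
\]
locally uniformly in $\Omega$, where $W$ is a Brownian motion. We integrate
against a nonnegative test function, divide by $t$ and let $t\downarrow0$ to
obtain $\tr(aD^2v_O)\le0$.
\end{proof}

\paragraph{Reduced functions and capacity}
For an arbitrary $E\subseteq\Omega$, let
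\[
 R_E=\inf\{w\in\sS_+(\Omega):w\ge1\text{ on }E\},\qquad
 \cp(E)=\int_\Omega\hR_E\,dx .
\]
Lemma \ref{lem:super}, applied to the open sets $\{w>1-\eps\}$, shows that
$R_E$ is the infimum of $v_O$ over open $O\supseteq E$. By (A3),
$\hR_E\in\sS_+(\Omega)$, and there are open sets
$G_1\supseteq G_2\supseteq\dots\supseteq E$ such that $\lim_kv_{G_k}$ has
regularization $\hR_E$ and equals $\hR_E$ almost everywhere. We call $(G_k)$
an \define{optimal sequence} for $E$. It remains optimal when intersected
with a fixed open neighborhood of $E$. Its existence shows that
\begin{equation}\label{equ:outer}
 \cp(E)=\inf\{\cp(O):O\supseteq E\text{ open}\}.
\end{equation}

\begin{definition}\label{def:equi}
The family $(\sP^x)$ is \define{equicontinuous} if for each $\eps>0$ there is
$\delta\in(0,1)$ with the following property. For every ball $\Omega$, every
open $O\subseteq\Omega$ and every $\bB(x,r)\subseteq\Omega\setminus O$,
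\[
 |v_O(y)-v_O(x)|\le\eps\sup_{\bB(x,r)}v_O
 \quad\text{whenever }|y-x|\le\delta r.
\]
\end{definition}

For such a family and any optimal sequence for $E$, we have
\begin{equation}\label{equ:unif}
 v_{G_k}\to\hR_E\quad\text{locally uniformly on }
 \Omega\setminus\overline{G_1}.
\end{equation}
Indeed, the functions decrease and are equicontinuous there, so their limit
is continuous and agrees with its regularization.

\subsection{An abstract Cartan theorem}

\begin{theorem}\label{thm:main}
Suppose that $(\sP^x)$ is equicontinuous. Then:
\begin{enumerate}
\item Every negligible set is polar, and so is every locally polar set.
\item In every ball $\Omega$, the set function $\cp$ is continuous along
increasing sequences of arbitrary sets. If $E\subseteq\Omega$ is analytic,
then
\[
 \cp(E)=\sup\{\cp(K):K\subseteq E\text{ compact}\}.
\]
\item For every analytic $E\subseteq\Omega$ and every $x\in\Omega$,
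\begin{equation}\label{equ:hit}
 \hR_E(x)=\sup_{\PP\in\sP^x}
 \PP\big[X_t\in E\text{ for some }t\in(0,\zeta)\big].
\end{equation}
\end{enumerate}
\end{theorem}

The proof rests on four lemmas, in all of which equicontinuity is assumed.
The first contains a Harnack inequality (compare \cite{LPS13}) and a weak
form of Frostman's maximum principle.

\begin{lemma}\label{lem:harnack}
There are constants $C_0,C_1\ge1$, depending only on $\sA$, such that:
\begin{enumerate}
\item If $O\subseteq\Omega$ is open and $\bB(x,r)\subseteq\Omega\setminus O$,
then $v_O(x)$ is at most $C_0$ times the mean of $v_O$ over $B(x,r)$.
\item If $\Omega=B(x_0,5\rho)$ and $\emptyset\ne A\subseteq B(x_0,\rho)$, then
$\hR_A\le C_1\sup_{\overline A}\hR_A$ on $\bB(x_0,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. For $y\in B(x,r)$ let $d(y)=r-|y-x|$, and let
$M=\sup_y d(y)^nv_O(y)<\infty$. On $\bB(y,d(y)/2)$ we have
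$v_O\le2^nMd(y)^{-n}$. With $\delta$ corresponding to $\eps=2^{-n-1}$ in
Definition \ref{def:equi}, it follows that
\[
 v_O\ge v_O(y)-\tfrac12Md(y)^{-n}\quad\text{on }B(y,\delta d(y)/2).
\]
Integration over this ball gives $d(y)^nv_O(y)-M/2\le C\int_{B(x,r)}v_O$,
with $C=C(n,\delta)$. Taking the supremum over $y$, we get
$r^nv_O(x)\le M\le2C\int_{B(x,r)}v_O$.

2. Let $y\in\bB(x_0,\rho)\setminus\overline A$, let $x$ be a nearest point of
$\overline A$, and let $d=|x-y|\le2\rho$. We apply part 1 along an optimal
sequence for $A$ which avoids $\bB(y,d/2)$. In the limit, $\hR_A(y)$ is at
most $C_0$ times the mean of $\hR_A$ over $B(y,d/2)$. This is at most
$3^nC_0$ times its mean over $B(x,3d/2)\subseteq B(x_0,4\rho)$, and so, by
superharmonicity, at most $3^nC_0\hR_A(x)$.
\end{proof}

\begin{lemma}\label{lem:global}
Let $\Omega=B(x_0,5\rho)$ and $A\subseteq B(x_0,\rho)$. If $\hR_A\equiv0$,
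there is $w\in\sS(\R^n)$ which is infinite on $A$ and finite outside
$B(x_0,4\rho)$.
\end{lemma}

\begin{proof}
Let $q(x)=9\rho^2-|x-x_0|^2$, and let $(G_k)$ be an optimal sequence for $A$
inside $B(x_0,\rho)$. By \eqref{equ:unif}, for each $j\ge1$ there is $k$ such
that $\int v_{G_k}\le2^{-j}$ and $v_{G_k}<2^{-j}q$ near
$\partial B(x_0,2\rho)$. Near $\partial B(x_0,4\rho)$ the opposite inequality
holds, since $q<0$ there. Hence
\[
 w_j=\begin{cases}
 v_{G_k}&\text{on }B(x_0,2\rho),\\
 \min(v_{G_k},2^{-j}q)&\text{on }B(x_0,4\rho)\setminus B(x_0,2\rho),\\
 2^{-j}q&\text{elsewhere}
 \end{cases}
\]
belongs to $\sS(\R^n)$ and equals $1$ on $A$. On each bounded set, the
supremum of $w_j^-$ and the integral of $|w_j|$ are $O(2^{-j})$. So
$w=\sum_jw_j$ has the required properties.
\end{proof}

The convergence in \eqref{equ:unif} gives no information at points close to
$G_1$. The next lemma gets around this by using different members of an
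optimal sequence in different places.

\begin{lemma}\label{lem:cover}
There is $\kappa=\kappa(n)$ with the following property. If
$A\subseteq V\subseteq\Omega$ with $V$ open, and $\eta>0$, then there is an
open set $O$ such that $A\subseteq O\subseteq V$ and
\[
 v_O\le\kappa(\hR_A+\eta)\quad\text{everywhere on }\Omega\setminus V.
\]
\end{lemma}

\begin{proof}
By (A4), $V$ is covered by $\kappa$ countable families of balls $B$ with
$\overline{3B}\subseteq V$, such that the balls $3B$ within each family are
disjoint. Since $v_O$ is subadditive in $O$ and $\hR_A$ is monotone in $A$,
we may assume that $A$ is covered by a single such family $(B_j)_{j\ge1}$ and
prove the bound without the factor $\kappa$.

Let $(G_k)$ be an optimal sequence for $A$ inside $\bigcup_jB_j$. The sphere
$\Sigma_j=\partial(2B_j)$ has the neighborhood $3B_j\setminus\overline{B_j}$,
which misses $G_1$. By \eqref{equ:unif}, we can choose $k_1\le k_2\le\dots$
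so that
\[
 v_{G_{k_j}}\le\hR_A+2^{-j}\eta\quad\text{on }\Sigma_j .
\]
Set $O_j=G_{k_j}\cap B_j$ and $O=\bigcup_jO_j$. Then
$A\subseteq O\subseteq V$.

We fix $m\ge1$ and $k\ge k_m$, and add the sets $O_m,\dots,O_1$ to $G_k$ one
at a time, in this order:
\[
 D_{m+1}=G_k,\qquad D_j=D_{j+1}\cup O_j\quad\text{for }j=m,\dots,1.
\]
The order guarantees that $A\subseteq D_{j+1}\subseteq D_j\subseteq G_{k_j}$.
Thus $v_{D_j}\le v_{G_{k_j}}$ and $\hR_A\le v_{D_{j+1}}$, so that
\begin{equation}\label{equ:step}
 v_{D_j}\le v_{D_{j+1}}+2^{-j}\eta
\end{equation}
holds on $\Sigma_j$. For $x\in\Omega\setminus\overline{2B_j}$, we apply
\eqref{equ:dpp} to both $D_j$ and $D_{j+1}$, with $\tau$ the first entry time
into $\overline{2B_j}\cup\Omega^c$. The two sets agree outside $B_j$, so the
event $\Lambda$ is the same for both. Moreover,
$X_\tau\in\Sigma_j\cup\partial\Omega$. Therefore \eqref{equ:step} holds at
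$x$ as well. Summing over $j$, we find that
\[
 v_{O_1\cup\dots\cup O_m}\le v_{D_1}\le v_{G_k}+\eta\quad\text{on }
 U_m=\Omega\setminus\bigcup_{j\le m}\overline{2B_j}.
\]
Now let $k\to\infty$. The set $U_m$ is open and the left-hand side is lower
semicontinuous, so we may pass to the regularization on the right. This gives
$v_{O_1\cup\dots\cup O_m}\le\hR_A+\eta$ on
$U_m\supseteq\Omega\setminus V$. Letting $m\to\infty$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $\Omega=B(x_0,5\rho)$, $A\subseteq B(x_0,\rho)$ and
$\eps_0=1/(4\kappa C_1)$. If $\hR_A\le\eps_0$ on $\overline A$, then $A$ is
polar.
\end{lemma}

\begin{proof}
Let $V$ be open with $A\subseteq V\subseteq B(x_0,\rho)$, and let $O$ be given
by Lemma \ref{lem:cover} with $\eta=1/(4\kappa)$. By Lemma
\ref{lem:harnack}(2), we have $v_O\le1/2$ on $\partial V$.

Fix $x\in\Omega\setminus\bB(x_0,\rho)$ and $\PP\in\sP^x$, and let
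$\sigma=\inf\{t:X_t\in V\}$. Then $\{\sigma<\zeta\}=\Gamma_V$, and
$X_\sigma\in\partial V$ on this event. The set $O$ is not visited before
$\sigma$. Lemma \ref{lem:super}, with $w=v_O$ and $\lambda\uparrow1$, yields
\[
 \PP[\Gamma_O]\le\EE^\PP\big[v_O(X_\sigma)\ind{\Gamma_V}\big]
 \le\tfrac12v_V(x).
\]
Hence $R_A(x)\le v_O(x)\le\frac12v_V(x)$. The infimum over $V$ gives
$R_A(x)\le\frac12R_A(x)$, that is, $R_A(x)=0$. By the minimum principle
$\hR_A\equiv0$, and Lemma \ref{lem:global} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
1. Let $u=\inf\sW$, with $\sW\subseteq\sS(U)$ as in the definition of a
negligible set. It suffices to show that
\[
 E=\{x\in U:\hat u(x)\le m,\ u(x)\ge\hat u(x)+1/m\}
\]
is polar for each integer $m\ge1$. Suppose that it is not. Let $S$ be the set
of those $x\in U$ for which $E\cap B(x,r)$ is nonpolar for every $r>0$. Then
$S$ is closed in $U$, and $E\setminus S$ is a countable union of polar sets.
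So $S\ne\emptyset$, and $E\cap S\cap B(x,r)$ is nonpolar for all $x\in S$ and
$r>0$.

By lower semicontinuity, $\hat u\le m$ on $S$. A real-valued lower
semicontinuous function on a Baire space has a point of continuity. Let $x_0$
be one for $\hat u|_S$, and set $c=\hat u(x_0)-\eps_0/(2m)$. For small $\rho$,
the ball $\Omega=B(x_0,5\rho)$ lies in $U$ and
\[
 \hat u\ge c\ \text{ on }\Omega,\qquad
 \hat u\le c+\eps_0/m\ \text{ on }S\cap\Omega .
\]
Let $A=E\cap S\cap B(x_0,\rho)$. For each $w\in\sW$, the function $m(w-c)$
belongs to $\sS_+(\Omega)$ and is at least $1$ on $A$. Therefore
$R_A\le m(u-c)$, and so $\hR_A\le m(\hat u-c)$. Since
$\overline A\subseteq S\cap\Omega$, we have $\hR_A\le\eps_0$ on $\overline A$.
By Lemma \ref{lem:gap}, $A$ is polar, which is a contradiction.

If $B$ is a ball and $w\in\sS_+(B)$, the family $\{w/j:j\ge1\}$ shows that
$\{w=\infty\}$ is negligible. A locally polar set is covered by countably
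many such sets, and so it is polar too.

\smallskip
2. Let $E_j\uparrow E$ and $z=\sup_j\hR_{E_j}\in\sS_+(\Omega)$. By part 1,
some $w\in\sS_+(\Omega)$ is infinite on
$\bigcup_j\{R_{E_j}>\hR_{E_j}\}$. Then $z+\eps w\ge1$ on $E$ for each
$\eps>0$, so $\hR_E\le z$ almost everywhere. This proves that
$\cp(E_j)\uparrow\cp(E)$. In view of \eqref{equ:outer}, Choquet's theorem (A5)
applies.

\smallskip
3. We first show that a polar set $N$ is almost surely not visited at
positive times, under any $\PP\in\sP^x$. Cover $\R^n\setminus\{x\}$ by
countably many balls $B(x_0,\rho)$ with $|x-x_0|>4\rho$. For each of them,
Lemma \ref{lem:global} gives a member of $\sS(\R^n)$ which is infinite on
$N\cap B(x_0,\rho)$ and finite at $x$. By Lemma \ref{lem:super}, used in
arbitrarily large balls, $N\setminus\{x\}$ is not visited. If $x\in N$, the
same conclusion and disintegration show that $x$ is not visited after any
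rational time $s$ with $X_s\ne x$. Such times accumulate at $0$, because
$\tr\langle X\rangle_t=t$.

By part 1, $\hR_E=1$ on $E$ outside a polar set. Lemma \ref{lem:super}, with
$w=\hR_E$ and $\sigma=0$, now gives ``$\ge$'' in \eqref{equ:hit}.

Next, we show that $v_K\ge R_K$ for compact $K\subseteq\Omega$. We may take
$\Omega=B(0,R)$. Let $O_j$ be the open $1/j$-neighborhood of $K$, for large
$j$, and choose $C$ so that $C(R^2-|y|^2)>1$ on all these sets. Fix
$x\in\Omega$ and pick $\PP_j\in\sP^x$ with
$\PP_j[\Gamma_{O_j}]\ge R_K(x)-1/j$. By (A6), we may assume that
$\PP_j\to\PP\in\sP^x$ weakly. For $T>0$ and $R'\in(|x|,R)$, let $F_j$ be the
set of paths which visit $\overline{O_j}$ at some time $t\le T$ and stay in
$\bB(0,R')$ on $[0,t]$. These sets are closed and decreasing, and
$\bigcap_jF_j\subseteq\Gamma_K$. A path in $\Gamma_{O_j}\setminus F_j$ either
has $\zeta>T$ or visits $O_j$ between the first hit of $\partial B(0,R')$ and
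$\zeta$. By Lemma \ref{lem:super} and the bound $\EE^{\PP_j}[\zeta]\le R^2$,
\[
 \PP_j[F_j]\ge R_K(x)-1/j-C(R^2-R'^2)-R^2/T.
\]
The portmanteau theorem gives $\PP[F_i]\ge\limsup_j\PP_j[F_j]$ for each $i$.
We let $i\to\infty$, $R'\uparrow R$ and $T\to\infty$ to get
$\PP[\Gamma_K]\ge R_K(x)$.

Finally, let $K\subseteq E$ be compact. We run a Brownian motion from $x$
until it leaves a small ball $B(x,r)$, and then concatenate with an
$\eps$-optimal kernel for $v_K$. This shows that the right-hand side of
\eqref{equ:hit} is at least the mean of $\hR_K$ over $\partial B(x,r)$, which
tends to $\hR_K(x)$ as $r\downarrow0$. By part 2, there are increasing compact
sets $K_j\subseteq E$ with $\cp(K_j)\to\cp(E)$. The superharmonic functions
$\sup_j\hR_{K_j}\le\hR_E$ have the same integral, so they are equal
everywhere. This proves ``$\le$'' in \eqref{equ:hit}.
\end{proof}

\subsection{Sufficient conditions for equicontinuity}
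We call $\sA$ \define{uniformly elliptic} if all its members are nonsingular,
and \define{rotation invariant} if $QaQ^{\top}\in\sA$ for all $a\in\sA$ and
all orthogonal $Q$. In the second case we use the mirror coupling of Lindvall
and Rogers \cite{LinRog86}, whose analytic counterpart is the method of Ishii
and Lions \cite{IshLio90}. A degenerate martingale can move parallel to the
usual mirror, so we tilt the mirror slightly.

\begin{proposition}\label{pro:suff}
If $\sA$ is uniformly elliptic or rotation invariant, then $(\sP^x)$ is
equicontinuous.
\end{proposition}

\begin{proof}
Let $v=v_O$ and $\bB(x,r)\subseteq\Omega\setminus O$. Let $m$ and $M$ be the
infimum and the supremum of $v$ on $\bB(x,r)$. For $y\in B(x,r)$ and every
stopping time $\tau$ which does not exceed the exit time from $B(x,r)$,
equation \eqref{equ:dpp} reads
\begin{equation}\label{equ:inside}
 v(y)=\sup_{\PP\in\sP^y}\EE^\PP[v(X_\tau)].
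\end{equation}

\emph{The uniformly elliptic case.} We use the estimate of Krylov and Safonov
\cite{KrySaf79}. It provides $c=c(\sA)>0$ such that, for every closed
$F\subseteq\bB(x,r)$ of at least half the volume of the ball, an admissible
martingale started in $\bB(x,r/2)$ hits $F$ by the time it leaves $B(x,r)$
with probability at least $c$. Such a set $F$ can be found in
$\{v\le(m+M)/2\}$, which is closed, or else in its complement. Let $\tau$ be
the first entry time into $F\cup B(x,r)^c$. By \eqref{equ:inside}, on
$\bB(x,r/2)$ we have $v\le M-c(M-m)/2$ in the first case and
$v\ge m+c(M-m)/2$ in the second. Halving the radius thus multiplies the
oscillation by at most $1-c/2$, and the claim follows by iteration.

\emph{The rotation-invariant case.} Given $a\in\sA$ and a unit vector $e$,
there is a unit vector $\nu=\nu(a,e)$, depending on $(a,e)$ in a Borel way,
with
\begin{equation}\label{equ:tilt}
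 \angle(\nu,e)\le\pi/12,\qquad \nu^{\top}a\nu\ge\frac1{25n}.
\end{equation}
To see this, complete $e=e_1$ to an orthonormal basis and pick $i$ with
$e_i^\top ae_i\ge1/n$. One of the vectors $\xi=e\pm e_i/4$ satisfies
$\xi^\top a\xi\ge1/(16n)$, and we normalize it.

Let $y\ne y'$ belong to $\bB(x,r/2)$, and let $\PP\in\sP^y$, with
$d\langle X\rangle_t=a_t\,dt$. Starting from $T_0=0$ and $Z_0=y'-y$, we define
recursively
\[
 dZ_t=-2\nu_t\nu_t^\top dX_t,\qquad
 \nu_t=\nu\big(a_t,Z_{T_k}/|Z_{T_k}|\big),\qquad T_k<t\le T_{k+1},
\]
where $T_{k+1}$ is the first time after $T_k$ at which
$|Z_t-Z_{T_k}|=|Z_{T_k}|/4$. We keep $Z$ constant after $T=\lim_kT_k$. The
integrand is bounded, so $Z$ is a continuous martingale, and continuity forces
$Z_T=0$ on $\{T<\infty\}$. The process $X'=X+Z$ starts at $y'$ and coincides
with $X$ after $T$. It is admissible, because $I-2\nu_t\nu_t^\top$ is
orthogonal.

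Before $T$, the angle between $\nu_t$ and $Z_t$ is at most
$\pi/12+\arcsin(1/4)\le\pi/6$. By It\^o's formula and \eqref{equ:tilt}, the
drift of $|Z|^{1/2}$ is
\[
 (\nu_t^\top a_t\nu_t)\,|Z_t|^{-3/2}
 \Big(1-\tfrac32\cos^2\angle(\nu_t,Z_t)\Big)\le-\frac{|Z_t|^{-3/2}}{200n}.
\]
Let $\tau$ and $\tau'$ be the exit times of $X$ and $X'$ from $B(x,r)$, and let
$\sigma=\tau\wedge\tau'$. Since $|Z|\le2r$ up to $\sigma$, stopping at
$\sigma\wedge T_k$ and letting $k\to\infty$ gives
\[
 \EE[\sigma\wedge T]\le200n(2r)^{3/2}|y-y'|^{1/2}.
\]
The mean-square displacement of each of $X$ and $X'$ at time $\sigma\wedge T$
equals $\EE[\sigma\wedge T]$. On $\{\sigma\le T\}$, one of them has moved by at
least $r/2$. So $\PP[\sigma\le T]\le C(|y-y'|/r)^{1/2}$, with $C=C(n)$. Outside
this event $X_\tau=X'_{\tau'}$. By Lemma \ref{lem:super},
\[
 \EE[v(X_\tau)]\le\EE[v(X'_{\tau'})]+M\,\PP[\sigma\le T]
 \le v(y')+CM(|y-y'|/r)^{1/2}.
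\]
We take the supremum over $\PP$, use \eqref{equ:inside}, and interchange $y$
and $y'$. The result is $|v(y)-v(y')|\le CM(|y-y'|/r)^{1/2}$.
\end{proof}

\subsection{Two extreme cases}

\paragraph{The Laplacian}
For $\sA=\{I/n\}$ there is nothing to control, and Theorem \ref{thm:main}
reduces to the classical theorems of Cartan, Choquet and Hunt.

\paragraph{A family for which the theorem fails}
Some hypothesis on $\sA$ is necessary. In the next example a submanifold can
be hit in one region, is locally polar in another, and carries a martingale
which travels from the first region to the second.

\begin{proposition}\label{pro:fail}
For $n=12$ there are $\sA$ and a Borel set which is negligible and locally
polar, but not polar.
\end{proposition}

\begin{proof}
We identify $\R^{12}$ with the triples $(x,y,z)$ of quaternions, and set
$f=z-xy\in\HH=\R^4$. Let $\xi\in\HH$ and $\chi\in\R$ be independent standard
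Gaussian variables. Consider the following matrices:
\begin{enumerate}
\item[(i)] the identity,
\item[(ii)] the covariances of $(\xi,0,\xi\beta)$, for $\beta\in\HH$,
\item[(iii)] the covariances of $(0,\xi,\chi e)$, for $e\in\HH$ with $|e|=1$.
\end{enumerate}
We normalize them to have trace one, and let $\sA$ be their closed convex
hull.

In each case the $x$- and $y$-components are uncorrelated, so $f$ has no
drift. Before normalization, the covariance $c$ of $df=dz-dx\,y-x\,dy$ is,
respectively,
\[
 (1+|x|^2+|y|^2)I_4,\qquad|\beta-y|^2I_4,\qquad|x|^2I_4+ee^\top .
\]
The drift of $1/|f|$ has the sign of $3f^\top cf/|f|^2-\tr c$. This quantity
is nonpositive in the first two cases and at most $2-|x|^2$ in the third. So
the truncations $\min(1/|f|,k)$, and hence $1/|f|$ itself, belong to
$\sS(\{|x|^2>2\})$. It follows that
\[
 E=\{f=0,\ \re x>2\}
\]
is locally polar.

For $\eps>0$, let $w_\eps=\min(0,\,2-\re x+\eps/|f|)$ on $\{\re x>3/2\}$, and
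let $w_\eps=0$ on $\{\re x<2\}$. The two definitions agree on the overlap, so
$w_\eps\in\sS(\R^{12})$. The function $\inf_\eps w_\eps$ vanishes on $E$, while
its regularization is $\min(0,2-\re x)$. Thus $E$ is negligible.

Now start at any point with $|x|<1/2$. While $f\ne0$, use the covariance (iii)
with $e=f/|f|$. Then $x$ stays fixed and, up to a linear time change, $|f|$ is
a Bessel process of dimension $1+3|x|^2/(1+|x|^2)<2$. So $f$ reaches zero. From
then on, use (ii) with $\beta=y$. This keeps $f=0$ while $x$ performs a
Brownian motion, and $E$ is hit almost surely. By Lemma \ref{lem:super}, applied
in a large ball, any $w\in\sS(\R^{12})$ which is infinite on $E$ is infinite on
all of $\{|x|<1/2\}$. This contradicts local integrability.
\end{proof}

We do not know whether negligible sets are locally polar for every $\sA$.

\section{Applications to fully nonlinear equations}\label{sec:appl}

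\subsection{Pucci's operator and $p$-plurisubharmonic functions}

\paragraph{Pucci's operator}
For $0<\lambda\le\Lambda$, let $\sA=\{a/\tr a:\lambda I\le a\le\Lambda I\}$.
Then $\sS(U)$ consists of the supersolutions of Pucci's maximal equation. This
set $\sA$ is both uniformly elliptic and rotation invariant.

\paragraph{The $p$-plurisubharmonic cone}
For an integer $1\le p\le n$, let
\[
 \sA_p=\{a:0\le a\le I/p,\ \tr a=1\}.
\]
The associated operator is the mean of the $p$ largest eigenvalues of the
Hessian, and $w\in\sS(U)$ means that $-w$ is $p$-plurisubharmonic in the sense
of \cite{HarLaw13}. The set $\sA_p$ is rotation invariant, and it is degenerate
when $p<n$.

\paragraph{Other invariant cones}
Every convex cone subequation defined by a symmetric condition on the real
eigenvalues of the Hessian is rotation invariant. Among them are the
$k$-Hessian cones, whose potential theory was developed in
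\cite{TruWan02,Lab02} by means of Hessian measures.

\begin{theorem}[Polar sets for convex operators]\label{thm:appl}
Let $\sA$ be uniformly elliptic or rotation invariant. Then all conclusions of
Theorem \ref{thm:main} hold. Moreover, for an analytic set $E\subseteq\R^n$ and
any $x\in\R^n$, the following are equivalent:
\begin{enumerate}
\item $E$ is polar,
\item every compact subset of $E$ is polar,
\item $\PP[X_t\in E\text{ for some }t>0]=0$ for all $\PP\in\sP^x$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{thm:main} applies by Proposition \ref{pro:suff}. A subset of a ball
is polar if and only if it has capacity zero. Indeed, if $\cp(A)=0$, then
$A\subseteq\{R_A>\hR_A\}$ is negligible, and the converse is immediate. By parts
2 and 3 of Theorem \ref{thm:main} and the minimum principle, each of the three
statements is therefore equivalent to $\hR_{E\cap\Omega}\equiv0$ for every ball
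$\Omega$ containing $x$.
\end{proof}

\subsection{The Kellogg property}
A set $E$ is \define{thin} at $x$ if $\hR_{E\cap\Omega}(x)<1$ for some ball
$\Omega$ containing $x$. For a bounded open set $D$ and $g\in C(\partial D)$,
the \define{upper Perron solution} is
\[
 u_g=\inf\Big\{w\in\sS(D):\liminf_{y\to\xi}w(y)\ge g(\xi)
 \text{ for all }\xi\in\partial D\Big\}.
\]

\begin{theorem}[Kellogg property]\label{thm:kellogg}
Let $\sA$ be uniformly elliptic or rotation invariant. Then:
\begin{enumerate}
\item For every set $E$, the points of $E$ at which $E$ is thin form a polar
set.
\item For every bounded open $D$ there is a polar set $N$ such that
\[
 \liminf_{y\to\xi}u_g(y)\ge g(\xi)\quad\text{for all }
 g\in C(\partial D)\text{ and }\xi\in\partial D\setminus N.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
1. Shrinking $\Omega$ decreases $\hR_{E\cap\Omega}$, so it suffices to consider
balls with rational centers and radii. For each of them, the set
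$E\cap\{\hR_{E\cap\Omega}<1\}$ is negligible.

2. Let $N$ be the set of points of $D^c$ at which $D^c$ is thin, and let
$\xi\in\partial D\setminus N$. Every $w$ in the definition of $u_g$ satisfies
$w\ge m=\min g$, so we may assume that $g(\xi)>m$. Given $c\in(m,g(\xi))$, choose
a ball $\Omega$ around $\xi$ with $g>c$ on $\partial D\cap\Omega$. The function
equal to $\min(w,c)$ on $D\cap\Omega$ and to $c$ on $\Omega\setminus D$ is
constant near each point of $\Omega\setminus D$, so it lies in $\sS(\Omega)$.
Hence $u_g\ge m+(c-m)\hR_{\Omega\setminus D}$ on $D\cap\Omega$. The right-hand
side is lower semicontinuous and equals $c$ at $\xi$.
\end{proof}

The one-sided form of part 2 reflects the control problem: the controller
profits from boundary points that can be hit, but is free to avoid those with a
low payoff.

\subsection{Failure of quasi-continuity}
A function on $\Omega$ is \define{quasi-continuous} if there are open sets $G$
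of arbitrarily small capacity such that its restriction to $\Omega\setminus G$
is continuous. Superharmonic, plurisubharmonic and $k$-convex functions have
this property for their respective capacities. Our last result shows that
Theorem \ref{thm:appl} could not have been obtained from it. The construction
uses the ``crushed ice'' obstacles of \cite{RauTay75}.

\begin{proposition}\label{pro:qc}
Let $3\le p<n$, $\sA=\sA_p$ and $\Omega=B(0,3)$. Some bounded member of
$\sS(\Omega)$ is not quasi-continuous.
\end{proposition}

\begin{proof}
Write $\R^n=\R^p\times\R^{n-p}$ and fix a unit vector $e\in\R^{n-p}$. For all
large $j$, let
\[
 \Pi_j=\R^p\times\{2^{-j}e\},\qquad r_j=2^{-j-3},\qquad s_j=r_j^{p/(p-2)}.
\]
Let $L_j\subseteq\Pi_j$ consist of the points $(\xi,2^{-j}e)$ with
$\xi\in2r_j\mathbb Z^p$ and $|\xi|\le1$. The balls $B(c,r_j)$, over all $j$ and
all $c\in L_j$, are pairwise disjoint and miss $\R^p\times\{0\}$. Set
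$h(t)=t^{2-p}+\frac{p-2}2t^2-\frac p2$ for $t\le1$ and $h(t)=0$ for $t\ge1$, so
that $h\ge0$ and $h(1)=h'(1)=0$. We define
\[
 b(x)=-\frac{p-2}2|x|^2,\qquad
 w(x)=b(x)+\sum_j\sum_{c\in L_j}r_j^2\,h\big(|x-c|/r_j\big).
\]
On $B(c,r_j)$, the function $w$ is $r_j^p|x-c|^{2-p}$ plus an affine function.
For $a\in\sA_p$ and $x\ne0$,
\[
 \tr\big(aD^2|x|^{2-p}\big)=(p-2)|x|^{-p}\big(p\,x^\top ax/|x|^2-1\big)\le0,
\]
so $|x|^{2-p}\in\sS(\R^n)$, by truncation. The partial sums in the definition of
$w$ are $C^{1,1}$ across the boundaries of the balls, and so they belong to
$\sS(\R^n)$. By (A2), so do $w$ and $\tilde w=\min(w,1)$. The latter is bounded
on $\Omega$, and
\begin{equation}\label{equ:spike}
 \tilde w=b\ \text{ on }\R^p\times\{0\},\qquad
 \tilde w\ge b+\tfrac12\ \text{ on }O_j=\bigcup_{c\in L_j}B(c,s_j).
\end{equation}

We claim that $\inf_j\cp(O_j)>0$. Let $\mu_j$ put mass $r_j^p$, uniformly, on
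each of the spheres $\Pi_j\cap\partial B(c,s_j/2)$ with $c\in L_j$. Its total
mass is bounded below, uniformly in $j$. Its potential
$\int|x-y|^{2-p}\mu_j(dy)$ is bounded above on $\Pi_j$, uniformly in $j$.
Indeed, the nearest sphere contributes at most $2^{p-2}$, and the others
contribute at most a Riemann sum of a locally integrable kernel.

Consider the Green potential of $\mu_j$ in the $p$-dimensional ball
$\Omega\cap\Pi_j$. It is uniformly bounded, so it is at most a constant times
the probability that Brownian motion in $\Pi_j$ hits $O_j$ before leaving
$\Omega$. At $y_j=((2,0,\dots,0),2^{-j}e)$, it is bounded below by a positive
constant. Since this Brownian motion, suitably slowed down, is admissible, we
get $\inf_jv_{O_j}(y_j)>0$. Lemma \ref{lem:harnack}(1), applied to
$\bB(y_j,1/2)$, proves the claim.

Let $G$ be open with $\cp(G)<\inf_j\cp(O_j)$. Then there are points
$x_j\in O_j\setminus G$. A subsequence converges to a point of
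$(\R^p\times\{0\})\cap(\Omega\setminus G)$. By \eqref{equ:spike}, the
restriction of $\tilde w$ to $\Omega\setminus G$ is discontinuous there.
\end{proof}

\appendix
\section{Standard facts}
For superharmonic functions, the statements in (A1)--(A3) can be found in
\cite{ArmGar01}. They carry over to $\sS$ because the inequalities
$\tr(aD^2w)\le0$ are preserved by convolution and by $L^1_{\rm loc}$ limits.

\paragraph{(A1)}
$\sS(U)$ is a convex cone containing the affine functions and $-|x|^2$, and
membership in it is a local property. Radial mollifications of $w\in\sS(U)$ are
smooth members of $\sS$ where they are defined. They increase to $w$ as the
radius decreases, and so do the spherical means of $w$. Two members which agree
almost everywhere are equal. A nonnegative member on a ball which vanishes at
one point vanishes identically.

\paragraph{(A2)}
$\sS(U)$ is closed under finite minima; to see this, mollify and approximate the
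minimum by smooth concave nondecreasing functions. On a connected set, an
increasing limit of members is either a member or identically infinite. Given
$w_j\in\sS(\R^n)$, we can add constants and rescale so that $w_j\ge0$ on
$B(0,j)$ and $\int_{B(0,j)}w_j\le2^{-j}$. Then $\sum_jw_j\in\sS(\R^n)$, and it is
infinite wherever some $w_j$ is.

\paragraph{(A3)}
If $\sW\subseteq\sS(U)$ is nonempty and locally uniformly bounded from below, and
$u=\inf\sW$, then $\hat u\in\sS(U)$ and $\hat u=u$ almost everywhere. By
Choquet's topological lemma, the infimum of some countable subfamily has the same
regularization.

\paragraph{(A4)}
For a bounded open $V$, let $d$ be the distance to $V^c$, and take a maximal
disjoint family of balls $B(x_j,d(x_j)/100)$ with $x_j\in V$. The balls
$B_j=B(x_j,d(x_j)/10)$ cover $V$, and $\overline{3B_j}\subseteq V$. If $3B_i$
meets $3B_j$, their radii are comparable. By a volume count, each $3B_j$ meets
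fewer than $\kappa=\kappa(n)$ others. A greedy coloring splits the balls $3B_j$
into $\kappa$ families, each consisting of disjoint balls.

\paragraph{(A5)}
Let a finite monotone set function on a Polish space be continuous along
increasing sequences and outer regular on compact sets. Then its value on an
analytic set is the supremum of its values on the compact subsets
\cite[Theorem 30.13]{Kec95}.

\paragraph{(A6)}
Each $\sP^x$ is weakly compact. Tightness and uniform moment bounds follow from
the Burkholder--Davis--Gundy inequality. Since $\sA$ is convex and compact, a
square-integrable continuous martingale $X$ is admissible exactly when
$X_t^\top MX_t-t\max_{a\in\sA}\tr(aM)$ is a supermartingale for every symmetric
matrix $M$. These conditions pass to weak limits.

\end{document}
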